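\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newenvironment{pf}[1]{\par\medskip\noindent{\em #1.}\,\,}{\hfill$\Box$\par\medskip}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cert}{cert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{median}

\begin{document}

\title{Noise sensitivity of monotone threshold circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
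Benjamini, Kalai and Schramm conjectured that a monotone Boolean function
computed by a threshold circuit of bounded depth and size $M$ withstands noise
of rate $(\log M)^{-O(1)}$. We show that such functions can be almost as
sensitive as monotonicity allows. There are monotone threshold circuits on $n$
bits, of constant depth and polynomial size, whose output is nondegenerate and
is asymptotically independent of the output after noise of rate
$n^{-1/2+o(1)}$. The exponent $1/2$ is optimal for monotone functions of any
complexity. In quasi-polynomial size we obtain the rate
$(\log n)^{O(1)}/\sqrt n$ with depth three. The main ingredient is a random
increasing function of $K$ real variables which always lies within distance
$1$ of their mean, and which at a typical point moves with a single coordinate
and is determined by $(\log K)^{O(1)}$ block sums.
\end{abstract}

\noindent{\em AMS Subject classification:\/ 60C05, 68Q06, 06E30}\\
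\noindent{\em Key words and phrases:\/ noise sensitivity, threshold circuit,
monotone function}\\
\noindent{\em Short title: Sensitive threshold circuits}

\section{Introduction}

Let $\omega$ be uniform on $\{0,1\}^n$ and, for $\ep\in[0,1/2]$, let
$\omega^\ep$ arise from $\omega$ by flipping the bits independently with
probability $\ep$. For $f:\{0,1\}^n\to\{0,1\}$, put
\[
\NS_\ep(f):=\Pro(f(\omega)\ne f(\omega^\ep)),\qquad
\Cov_\ep(f):=\Cov(f(\omega),f(\omega^\ep)).
\]
In terms of Fourier--Walsh coefficients,
\begin{equation}\label{e.fourier}
\Cov_\ep(f)=\sum_{S\neq\emptyset}\hat f(S)^2(1-2\ep)^{|S|}.
\end{equation}
Hence $\Cov_\ep(f)$ is nonincreasing in $\ep$, while $\NS_\ep(f)$ is
nondecreasing and at most $1/2$. Logarithms are to base $2$, and
$[K]:=\{1,\dots,K\}$.

\begin{definition}
A sequence $\{f_n\}$ is {\em sensitive at rate} $\{\ep_n\}$ if
$\Pro(f_n(\omega)=1)$ is bounded away from $0$ and $1$ for large $n$ and
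$\Cov_{\ep_n}(f_n)\to0$.
\end{definition}

The total influence of a monotone function of $n$ bits is at most $\sqrt n$,
and so
\begin{equation}\label{e.monotone}
\NS_\ep(f)\le\ep\sqrt n\qquad\mbox{for monotone }f.
\end{equation}
Mossel and O'Donnell \cite{MO} showed that the exponent $1/2$ is the right one,
using iterated majorities and a random formula of Talagrand \cite{T}. The
natural circuits for the former have unbounded depth, and the latter has about
$2^{\sqrt n}$ terms. Our question is how much sensitivity is possible when both
depth and size are small.

\begin{definition}
A {\em threshold gate} outputs $1$ if a given weighted sum of its input bits is
at least a given number, and $0$ otherwise. A {\em threshold circuit} is an
acyclic network of such gates. It is {\em monotone} if all weights are
nonnegative. Its {\em size} is the number of wires and its {\em depth} is the
largest number of gates on a directed path.
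\end{definition}

AND and OR gates of any fan-in are examples of monotone threshold gates. In the
circuits that we construct, all weights equal $1$ and wires may be repeated.

Several classes of circuits are known to be stable under small noise. For
circuits of AND, OR and NOT gates of depth $d$ and size $M$ one has
$\NS_\ep\le\ep\,O(\log M)^{d-1}$; this is Boppana's sharpening \cite{Bo} of the
theorem of Linial, Mansour and Nisan \cite{LMN}. Peres \cite{P} proved that
$\NS_\ep=O(\sqrt\ep)$ for a single threshold gate, and Kane \cite{Kane} that
$\NS_\ep=O(\sqrt{\ep\log M})$ for an AND of $M$ threshold gates. See \cite{GS}
for circuits containing a few threshold gates. Since parity has small threshold
circuits of depth two, a general statement needs some form of monotonicity.
Benjamini, Kalai and Schramm proposed one in 1999 (\cite{BKS}, Conjecture 7.3
and the discussion after it), and Kalai restated it in his 2018 ICM paper
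(\cite{Ka}, Conjecture 9). We give it here with the exponent of the logarithm
left free.

\begin{conjecture}\label{conj}
For every $d$ there is a $C$ such that
$\NS_{(\log M_n)^{-C}}(f_n)\to0$ whenever $M_n\to\infty$ and\\
(i). $f_n$ is computed by a monotone threshold circuit of depth $d$ and size at
most $M_n$, or, more generally,\\
(ii). $f_n$ is monotone and is computed by a threshold circuit of depth $d$ and
size at most $M_n$.
\end{conjecture}

One motivation in \cite{BKS} was that (ii) would show that iterated
$3$-majority has no threshold circuits of bounded depth and polynomial size.
For monotone circuits, lower bounds of this kind are due to Yao \cite{Y} and to
H{\aa}stad and Goldmann \cite{HG}. Our main result says that both parts of the
conjecture fail, and that bounded depth and polynomial size do not even improve
the exponent in (\ref{e.monotone}).

\begin{theorem}\label{t.main}
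There are an absolute constant $d$ and functions $f_n:\{0,1\}^n\to\{0,1\}$,
computed by monotone threshold circuits of depth $d$ and size $n^{O(1)}$, which
are sensitive at a rate $\ep_n=n^{-1/2+o(1)}$.
\end{theorem}

If the size may be quasi-polynomial, then three layers suffice, and only the
bottom one needs gates other than AND and OR.

\begin{theorem}\label{t.three}
There are a constant $C$ and functions $f_n:\{0,1\}^n\to\{0,1\}$ which are
sensitive at rate $(\log n)^C/\sqrt n$, such that for large $n$ the function
$f_n$ is an OR of ANDs of monotone threshold gates, of size at most
$2^{(\log n)^C}$.
\end{theorem}

One might still hope that an inverse polylogarithmic part of the Fourier weight
always lies on polylogarithmic levels. This is measured by the quantity
$J(f):=\sum_{S\ne\emptyset}\hat f(S)^2/|S|$ from \cite{BKS}. A change of one
parameter in our constructions rules this out too.

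\begin{corollary}\label{c.J}
For each of the two types of circuits in Theorems \ref{t.main} and
\ref{t.three}, there are $\eta>0$ and functions $f_n$ of $n$ bits, computed by
such circuits, with $\Pro(f_n(\omega)=0)\to1/e$ and $J(f_n)=O(n^{-\eta})$.
\end{corollary}

\noindent
{\bf Remarks.} (i). The functions in Theorem \ref{t.main} are sensitive to
noise under which iterated $3$-majority on the same number of bits is stable.
So no weakening of Conjecture \ref{conj} to a smaller noise rate can separate
that function from these circuits.\\
(ii). The circuits are obtained by the probabilistic method, and the depth in
Theorem \ref{t.main} is a large constant. We do not know whether polynomial
size is possible in Theorem \ref{t.three}.

\medskip
We now describe the two steps behind these results. A threshold gate can read
the sum of a block of variables, which leads to the following notion.

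\begin{definition}
Let $F$ be a function on $\R^K$ or $\{0,1\}^K$. A partition $\calP$ of $[K]$
into intervals is a {\em certificate} for $F$ at $u$ if $F(u')=F(u)$ for every
$u'$ having the same sum as $u$ over each part of $\calP$. The least number of
parts in a certificate is denoted by $\cert(F,u)$.
\end{definition}

The mean $\bar u$ of $u\in\R^K$ has a certificate with one part, but each
coordinate moves it only at rate $1/K$. The next result says that a bounded
change of the mean can transfer all of this dependence to one coordinate, while
keeping the function monotone and the certificates short. We write $e_i$ for
the $i$th unit vector.

\begin{proposition}\label{p.est}
There are absolute constants $c\ge1$ and $\delta_1>0$ with the following
property. For every $K=2^h$, $h\ge1$, there are a positive integer
$P\le(2h)^c$ and a random continuous nondecreasing function $N:\R^K\to\R$ such
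that the following hold.\\
(i). For every outcome and all $u,i$, we have $|N(u)-\bar u|\le1$ and
$N(u+PKe_i)=N(u)+P$.\\
(ii). For every $w\in\R^K$, the function $u\mapsto N(u+w)-\bar w$ has the same
law as $N$.\\
(iii). For every $u$, with probability at least $3/4$ there is an $i$ such that
\begin{equation}\label{e.follow}
N(u+v)=N(u)+v_i\qquad\mbox{whenever }\|v\|_\infty\le\delta_1.
\end{equation}
(iv). For every $u$, $\E[\cert(N,u)]\le(2h)^c$.
\end{proposition}

Theorem \ref{t.three} follows from this by standard amplification. To reach
polynomial size, we take $K$ much smaller than $n$, put independent copies of
$N$ at the vertices of a tree, and use the periodicity in (i) to evaluate a
whole branch of the tree by one weighted sum.

\begin{proposition}\label{p.tree}
There are absolute constants $C_0\ge1$ and $L_0$ with the following property.
Let $K=2^h$, $L=K^\ell$ and $\lambda=\log L$, where $h,\ell$ are positive
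integers, and assume that $L\ge L_0$ and $K\ge\lambda$. Then some monotone
threshold circuit on $L^2$ bits, of depth $6$ and size at most
$L^{C_0}2^{(2h)^{C_0}}$, computes a function $g$ with
$\NS_{1/L}(g)\ge\lambda^{-2\ell}$.
\end{proposition}

\section{Proof for the estimator of the mean}

In this section we prove Proposition \ref{p.est}. The function $N$ will be
given by a random formula. To double the number of dyadic generations that a
formula covers, we place a coarse copy on top of fine copies. Block sums then
determine the fine copies well enough, except for a bounded expected number of
them. This composition increases the distance to the mean by a constant factor,
and a correction step of bounded expected cost restores it. Since only
$\lceil\log h\rceil$ doublings are needed, the total cost is polynomial in $h$.

\medskip\noindent
{\bf Estimators.}
For a dyadic interval $I\subseteq[K]$, let $\bar u_I$ be the mean of $u$ over
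$I$. An {\em estimator on $I$ with error $s$} is a random nondecreasing
function $F$ of $(u_i)_{i\in I}$ such that
\begin{itemize}
\item adding $t$ to all coordinates adds $t$ to $F$,
\item $|F(u)-\bar u_I|\le s$ for every outcome and every $u$,
\item for each $u$, the law of $F(u)-\bar u_I$ is symmetric about $0$.
\end{itemize}
Monotonicity and the first property make $F$ $1$-Lipschitz in the supremum
norm. A coordinate $u_i$ is an estimator on $\{i\}$ with error $0$.

We combine estimators by two kinds of random gates. A {\em switch} of period
$\mu$ is the function
\[
(x,y)\mapsto\frac{x+y}2+\frac12\dist(x-y+U,\mu\Z)-\frac\mu8,
\]
where $U$ is uniform on $[0,\mu]$. We call $x-y+U$ modulo $\mu$ its
{\em phase}. A {\em clamp} of tolerance $w$ is the function
\[
(x,y)\mapsto\med(x,\,y-\rho,\,y+\rho),
\]
where $\rho$ is uniform on $[3w,4w]$. Different gates use independent
randomness. Both kinds of gate are continuous and piecewise linear, with
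gradient $(1,0)$ or $(0,1)$ on each piece. In particular they are nondecreasing
and commute with adding a constant to both inputs.

The phase of a switch is uniform and independent of all randomness in its
inputs. So a switch outputs the average of its inputs plus an independent
uniform variable on $[-\mu/8,\mu/8]$. If its inputs are independent estimators
with error $s$, either both on $I$ or on the two halves of $I$, then its output
is an estimator on $I$ with error $s+\mu/8$. In the second case we call the
switch {\em splitting}.

\medskip\noindent
{\bf Correctors.}
Let $A=2^a$, where $a$ is a sufficiently large even absolute constant, and put
\[
B=32,\qquad \delta_0=4B/A,\qquad\kappa=2A^{2/3},
\]
\[
w_k=5^{-k-1},\qquad m_k=3a+7k,\qquad\mu_k=A^{-1/2}16^{-k}\qquad(k\ge0).
\]
For large $a$ we have $A\ge2B$, $\kappa\delta_0\le1/4$, and
$\mu_k\le m_k\mu_k/8\le w_k/2$ for all $k$.

A {\em corrector} on $I$ of scale $1$ is the following formula. Its input
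positions, which we call {\em slots}, are to be filled with independent
estimators on $I$ with error $A$. For each $k\ge0$, let $X_k$ be the output of
a complete binary tree of switches, of height $m_k$ and period $\mu_k$, applied
to its own $2^{m_k}$ slots. The $k$th clamp has tolerance $w_k$ and computes
\[
R_k=\med(X_k,\,R_{k+1}-\rho_k,\,R_{k+1}+\rho_k).
\]
The output of the corrector is $R_0$. To give this a meaning, start the
recursion from $R_m=\bar u_I$ and let $m\to\infty$. Whatever the values in the
slots are, downward induction gives
\begin{equation}\label{e.R}
|R_k-\bar u_I|\le5^{-k}.
\end{equation}
As clamps are $1$-Lipschitz, the convergence is uniform. Negating both inputs
of a clamp negates its output, so symmetry of the error is preserved. Thus
$R_0$ is an estimator on $I$ with error $1$. For a corrector of scale $s$, all
periods, tolerances and errors are multiplied by $s$.

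\medskip\noindent
{\bf Modules.}
We define a {\em module} of height $h$ and scale $s$ on $I$, where $|I|\ge2^h$,
by recursion on $h$. Each of its slots belongs to a dyadic subinterval of
length $2^{-h}|I|$. For $h=1$ the module is one splitting switch of period $s$.
For $h\ge2$, take a corrector on $I$ of scale $s$. In each of its slots put a
module of height $\lceil h/2\rceil$ and scale $As$, called an {\em upper}
module. In each slot of each upper module put a module of height
$\lfloor h/2\rfloor$ and scale $Bs$, called a {\em lower} module.

A filling of the slots of a module of scale $s$ is {\em admissible} if it
consists of independent estimators with error $s/2$. By induction, the output
is then an estimator with error $s$. Indeed, the lower modules have outputs
with error $Bs\le As/2$, so the upper modules have outputs with error $As$, as
the corrector requires.

We let $N$ be the module of height $h$ and scale $1$ on $[K]$, with each slot
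filled by the corresponding coordinate.

\medskip\noindent
{\bf Slacks.}
All these formulas are rooted trees, whose nodes are gates and slots. Fix $u$
and evaluate every node at $u$. The {\em slack} of an input of a gate is the
largest $t$ such that changing this input alone by at most $t$ does not change
the output of the gate. Every gate has an input of slack $0$. The other input
has slack uniform on $[0,\mu/4]$ for a switch, as a function of the phase, and
slack $\bigl||x-y|-\rho\bigr|$ for a clamp.

We make one exception. A clamp on $I$ of tolerance $w$ is {\em resting} if its
first input satisfies $|x-\bar u_I|\le w$. By (\ref{e.R}), its second input
always satisfies $|y-\bar u_I|\le w$. So a resting clamp outputs $x$, and its
second input has slack at least $w$. We redefine this slack to be $\infty$.

The {\em allowance} $\alpha(v)$ of a node $v$ in a given formula is the largest
slack on the path from $v$ to the root, and is $0$ at the root. The node is
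{\em $\delta$-open} if $\alpha(v)\le\delta$. A gate is {\em $\delta$-bad} if
both its inputs have slack at most $\delta$, or if it is a clamp of tolerance
at most $\delta$. Let $D(\delta)$ be the number of gates of the formula that
are $\delta$-open and $\delta$-bad, and let $Z(\delta)$ be the number of
$\delta$-open slots. The open nodes form a subtree which branches only at bad
gates, so
\begin{equation}\label{e.ZD}
Z(\delta)\le1+D(\delta).
\end{equation}

In the next two lemmas, each slot $v$ carries a random variable $\Phi_v\ge0$
which depends only on the randomness used to fill that slot, and
$\E[\Phi_v]\le\phi$ for all $v$.

\begin{lemma}\label{l.corr}
For a corrector of scale $1$ and $0<\delta\le\delta_0$,
\[
\E[D(\delta)]\le\frac{\kappa\delta}2,\qquad
\E\sum_{v:\,\alpha(v)\le\delta}\Phi_v\le3\phi,\qquad
\E\sum_{v:\,\alpha(v)<\infty}\Phi_v\le2A^3\phi .
\]
\end{lemma}

\begin{pf}{Proof}
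The difference $X_k-\bar u_I$ is an average of $2^{m_k}$ independent symmetric
variables bounded by $A$, plus a term of modulus at most
$m_k\mu_k/8\le w_k/2$. By Hoeffding's inequality, the $k$th clamp fails to rest
with probability at most
\begin{equation}\label{e.hoeff}
2\exp\bigl(-2^{m_k}w_k^2/(8A^2)\bigr)\le2\exp(-5^kA/200).
\end{equation}
For $k\ge1$, let $E_k$ be the event that none of the clamps $0,\dots,k-1$
rests. Since $2^{m_k}/\mu_k=A^{7/2}2048^k$, we get for large $a$ that
\begin{equation}\label{e.sum}
\sum_{k\ge1}\Pro(E_k)\,2^{m_k}/\mu_k\le1.
\end{equation}

Let level $k$ consist of the $k$th clamp together with the switches and slots
of $X_k$. For $k\ge1$, its nodes have finite allowance only on $E_k$. This
event depends only on $X_0,\dots,X_{k-1}$, and hence is independent of levels
$k,k+1,\dots$. Each of the $2^{m_k}$ gates of level $k$ is $\delta$-bad with
probability at most $4\delta/\mu_k$. For the clamp, this follows by
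conditioning on its inputs, which gives the bound $2\delta/w_k$; this bound is
trivially valid also when $w_k\le\delta$. By (\ref{e.sum}), the levels $k\ge1$
together contribute at most $4\delta$ to the first expectation and at most
$\phi$ to each of the others.

Level $0$ has $A^3$ slots, which proves the third bound. Its clamp is bad with
probability at most $10\delta$. The phases of its switches are i.i.d.\ and
independent of the slots. So the nodes that are $\delta$-open within the tree
$X_0$ form a Galton--Watson tree with $3a$ generations, independent of the
slots, in which there are two children with probability $q\le4\delta\sqrt A$
and otherwise one. For large $a$ we have $3aq\le1/2$. The expected number of
open slots in it is $(1+q)^{3a}\le2$, which proves the second bound. The
expected number of branchings is $(1+q)^{3a}-1\le6aq$. Therefore
$\E[D(\delta)]\le(14+24a\sqrt A)\delta\le A^{2/3}\delta$.
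\end{pf}

In a module, whether a slot is open depends on the value in that slot. The next
lemma removes this dependence.

\begin{lemma}\label{l.dec}
If the slots of a module are filled with independent estimators with error $r$,
then for $t\ge0$,
\[
\E\sum_{v:\,\alpha(v)\le t}\Phi_v\le\phi\,\E[Z(t+2r)].
\]
\end{lemma}

\begin{pf}{Proof}
Let $v$ be a slot belonging to the interval $I$. Let $\alpha^\circ(v)$ be the
allowance that $v$ gets when its value alone is replaced by $\bar u_I$. This
replacement moves each node on the path from $v$ to the root by at most $r$ and
moves no other node. Hence each finite slack on the path changes by at most
$r$. The infinite slacks on the path are the same before and after, since they
are decided by first inputs of clamps that lie off the path. Thus
$\alpha(v)\le t$ implies $\alpha^\circ(v)\le t+r$, which in turn implies
$\alpha(v)\le t+2r$. As $\alpha^\circ(v)$ is independent of $\Phi_v$,
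\[
\E[\Phi_v;\,\alpha(v)\le t]\le\phi\,\Pro(\alpha^\circ(v)\le t+r)
\le\phi\,\Pro(\alpha(v)\le t+2r).
\]
Now sum over $v$.
\end{pf}

Call a node of a module {\em closed} if its allowance is infinite, or if it is
the root of a submodule of some scale $s$ and has allowance at least $2s$. A
gate is {\em live} if neither it nor any of its ancestors is closed. Passing to
a subformula can only decrease allowances, so a live gate is also live in every
subformula that contains it.

\begin{lemma}\label{l.mod}
For an admissibly filled module of height $h$ and scale $s$, and every $u$,\\
(i). $\E[D(\delta)]\le\kappa\delta/s$ for $0<\delta\le\delta_0s$,\\
(ii). the expected number of live splitting switches is at most
$T_h:=(6A^3)^{\lceil\log h\rceil}$.
\end{lemma}

\begin{pf}{Proof}
We use induction on $h$, and by scaling we may take $s=1$. For $h=1$ there is
one switch, which is bad with probability at most $4\delta$.

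Let $h\ge2$ and consider one upper module. It has scale $A$, so the induction
hypothesis and (\ref{e.ZD}) give $\E[Z(4B)]\le1+\kappa\delta_0\le2$. Its slots
are filled with estimators with error $B$. Hence by Lemma \ref{l.dec}, within
this module,
\begin{equation}\label{e.two}
\E\sum_{v:\,\alpha(v)\le2B}\Phi_v\le2\phi.
\end{equation}

For (i), let $\Phi_v$ be the value of $D(\delta)$ for the lower module in slot
$v$. As $\delta\le2B$, the formula consisting of one upper module and its lower
modules has on average at most
$\kappa\delta/A+2\kappa\delta/B\le3\kappa\delta/B$ open bad gates. The first
two bounds of Lemma \ref{l.corr} now give
\[
\E[D(\delta)]\le\kappa\delta/2+9\kappa\delta/B\le\kappa\delta.
\]

For (ii), note that a lower module contains live gates only if its root has
allowance less than $2B$. Apply (\ref{e.two}) with $\Phi_v$ equal to the number
of live splitting switches of that module, and then the third bound of Lemma
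\ref{l.corr}. The expectation in (ii) is at most
$2A^3(T_{\lceil h/2\rceil}+2T_{\lfloor h/2\rfloor})\le T_h$.
\end{pf}

\begin{pf}{Proof of Proposition \ref{p.est}}
Put $P=A^{\lceil\log h\rceil}$ and $\delta_1=\delta_0/2$, and choose $c$ so that
$P$ and $T_h+1$ are at most $(2h)^c$ for all $h$.

(i) and (ii). We already know that $N$ is an estimator with error $1$. Given
$w\in\R^K$, replace the function $F$ computed at each node, on an interval $I$,
by $u\mapsto F(u+w)-\bar w_I$. The new functions satisfy the same recursions,
except that at a switch with inputs on $I_1$ and $I_2$ the variable $U$ is
shifted by $\bar w_{I_1}-\bar w_{I_2}$ modulo the period. This proves (ii). If
$w=PKe_i$, all the shifts are multiples of $P$. Every period is an integer
power of $2$ not exceeding $P$, so the shifts have no effect. This proves (i).

(iii). By Lemma \ref{l.mod}, $D(\delta_0)=0$ with probability at least $3/4$.
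On this event the $\delta_0$-open nodes form a single path from the root. Any
infinite path in the formula eventually runs through all the clamps of one
corrector, and all but finitely many of these are bad. So our path is finite
and ends at a coordinate $u_i$.

Let $\|v\|_\infty\le\delta_1$. We show, from the bottom up, that passing from
$u$ to $u+v$ adds $v_i$ to each node of the path. Let $g$ be a gate on the
path, and write $x$ for its input on the path and $y$ for the other. The input
$y$ moves by some $t$ with $|t|\le\delta_1$. Its slack exceeds $\delta_0$, and
this is so even before the redefinition at resting clamps, since the clamps on
the path have tolerance greater than $\delta_0$. Hence
\[
g(x+v_i,y+t)=v_i+g(x,y+t-v_i)=v_i+g(x,y).
\]

(iv). By (\ref{e.hoeff}), almost surely every corrector has a resting clamp.
Then there is no infinite path of live gates, so there are only finitely many
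live gates. Starting from $[K]$, halve each interval that carries a live
splitting switch. By Lemma \ref{l.mod}, the resulting partition $\calP$ has on
average at most $T_h+1$ parts. The interval of each live gate, and of each
input of a live gate, is a union of parts.

Let $u'$ have the same sums as $u$ over the parts. We claim that each live gate
and each input of a live gate moves by at most its allowance when $u$ is
replaced by $u'$. Applied to the root, this shows that $\calP$ is a
certificate.

A coordinate among these nodes is a part of $\calP$ and does not move. A closed
node with finite allowance is an estimator with error $s$ and allowance at
least $2s$, on an interval whose mean is unchanged, so the claim holds for it.
For live gates we argue from the bottom up. Let $g$ be a live gate with
allowance $\alpha$ which is not a resting clamp. Write $x$ for an input of
slack $0$ and $y$ for the other one, of slack $t$. Their new values satisfy
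$|x'-x|\le\alpha$ and $|y'-y|\le\max(\alpha,t)\le\alpha+t$. Therefore
\[
g(x',y')\le g(x+\alpha,y+\alpha+t)=\alpha+g(x,y+t)=\alpha+g(x,y),
\]
and the lower bound follows in the same way. Finally, let $g$ be a resting
clamp on $I$, so that its output at $u$ is its first input $x$. Both $x$ and
the new second input $y'$ lie within the tolerance of $\bar u_I=\bar u'_I$.
Thus $x\in[y'-\rho,y'+\rho]$. The new output is the point of this interval
nearest to $x'$, and so its distance to $x$ is at most $|x'-x|\le\alpha$.
\end{pf}

\section{Proof for the tree of estimators}

\begin{pf}{Proof of Proposition \ref{p.tree}}
We first define an integer-valued function $V$ and a lower bound $F$ for it.
We then show that noise changes $F$ with the required probability, and lastly
that the events $\{F\ge\theta\}$ have small circuits. Throughout, $L$ is large.
Put
\[
s=\lceil2\lambda/\delta_1\rceil,\quad \Lambda=s+3,\quad p=sP,\quad
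W=\Lambda K,\quad Q=pW,\quad T=\lceil20(2h)^c\rceil .
\]
Since $\lambda\le K$ and $2h\le K$, we have $Q=K^{O(1)}$ and hence
$Q^\ell=L^{O(1)}$.

Consider the $K$-ary tree of height $\ell$ with root $o$. Give each of its $L$
leaves its own block of $L$ consecutive bits, and let $z_v$ be the sum of the
bits of the leaf $v$. To each other vertex $v$ attach a copy $N_v$ of $N$ and a
uniform variable $\xi_v\in\{0,\dots,\Lambda-1\}$, all independent. For
$u\in\Z^K$ let $G_v(u)=\lfloor sN_v(u/s)\rfloor$. Then
\begin{equation}\label{e.G}
|G_v(u)-\bar u|\le s+1,\qquad G_v(u+Qe_i)=G_v(u)+p\Lambda .
\end{equation}
Let $V_v=z_v$ at a leaf. At a vertex $v$ with children $v1,\dots,vK$, let
\[
V_v=\Bigl\lfloor\frac{G_v(V_{v1},\dots,V_{vK})+\xi_v}{\Lambda}\Bigr\rfloor,
\]
and put $V=V_o$. For $v$ at height $t$, let $Y_v$ be $\Lambda^{-t}$ times the
mean of $z$ over the leaves below $v$. Since $1+(s+1+2)/\Lambda=2$, induction
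gives $|V_v-Y_v|\le2$. So the integers $b_v:=\lceil Y_v\rceil-2$, which depend
on the bits only, satisfy
\begin{equation}\label{e.b}
b_v\le V_v\le b_v+4 .
\end{equation}
Write $b^v=(b_{v1},\dots,b_{vK})$, and let $b^v[i,y]$ be this vector with its
$i$th entry replaced by $y$.

For a partition $\calP$ of $[K]$ into $k\le T$ intervals and
$\sigma\in\Z^k$, let $H_{v,\calP}(\sigma)$ be the minimum of $G_v$ over the
integer vectors whose sums over the parts are $\sigma_1,\dots,\sigma_k$. This
is nondecreasing in $\sigma$, since smaller sums can be reached by lowering
entries. By (\ref{e.G}), adding $Q$ to one $\sigma_j$ adds $p\Lambda$ to it.
Let $\Gamma_v(u)$ be the maximum over all such $\calP$ of $H_{v,\calP}$,
evaluated at the sums of $u$ over the parts. Then $\Gamma_v$ is nondecreasing
and $\Gamma_v(u)\le G_v(u)$, with equality if $\cert(N_v,u/s)\le T$.

Now take a branch $v_0,v_1,\dots,v_\ell=o$, where $v_0$ is a leaf and $v_{t-1}$
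is the $i_t$th child of $v_t$. Define
\[
\psi_t(y)=\Bigl\lfloor
\frac{\Gamma_{v_t}(b^{v_t}[i_t,y])+\xi_{v_t}}{\Lambda}\Bigr\rfloor,
\qquad y_0=z_{v_0},\qquad y_t=\psi_t(y_{t-1}).
\]
Let $F$ be the maximum of $y_\ell$ over the $L$ branches. By (\ref{e.b}) and
induction, $y_t\le V_{v_t}$. Thus $F\le V$ on all inputs.

\medskip\noindent
{\bf The effect of noise.}
Write $\omega'=\omega^{1/L}$. We claim that for some integer $\theta$,
\begin{equation}\label{e.claim}
\Pro\bigl(F(\omega)=V(\omega)=\theta,\ V(\omega')=\theta-1\bigr)
\ge\lambda^{-2\ell},
\end{equation}
where the probability is also over the $N_v$ and $\xi_v$. We reveal $\omega$,
the $N_v$, $\omega'$ and the $\xi_v$, in this order. The vectors $b^v$ are
always evaluated at $\omega$.

The mean of $z$ over all leaves has variance $1/4$. So with probability at
least $1/2$, this mean is within $1$ of $L/2$ and all leaves have
$z_v\ge L/4$. Fix such an $\omega$. Then $V(\omega)$ is one of the at most
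seven integers within distance $3$ of $\Lambda^{-\ell}L/2$.

Call a non-leaf vertex $v$ {\em good} if $N_v$ satisfies (\ref{e.follow}) at
$b^v/s$ for some $i$, which is then unique, and
$\cert(N_v,(b^v+je_i)/s)\le T$ for $j=0,\dots,4$. If (\ref{e.follow}) holds
with index $i$, then $N_v(u)-u_i$ is constant near each of these five points,
because $4<s\delta_1$. By Proposition \ref{p.est}(ii), the probability that
(\ref{e.follow}) holds with index $i$ and that the condition on the certificate
fails for a given $j$ is therefore at most
\[
\Pro\bigl(N(u)-u_i\mbox{ is constant near }u=0,\ \cert(N,0)>T\bigr).
\]
These events are disjoint for different $i$, so by Markov's inequality their
probabilities add up to at most $1/20$. Hence $v$ is good with probability at
least $3/4-5/20=1/2$. Start at $o$ and move from each good vertex to its $i$th
child. By independence, with probability at least $2^{-\ell}$ we reach a leaf.
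Suppose that we do, and let $v_0,\dots,v_\ell$ be the branch obtained.

For $v=v_t$ and $i=i_t$, $t\ge1$, we have
\begin{equation}\label{e.local}
G_v(b^v+x)=G_v(b^v)+x_i\qquad\mbox{for }x\in\Z^K,\ \|x\|_\infty\le2\lambda .
\end{equation}
By (\ref{e.b}), goodness and (\ref{e.local}), at the input $\omega$,
\[
\Gamma_v(b^v[i,V_{vi}])=G_v(b^v[i,V_{vi}])=G_v(V_{v1},\dots,V_{vK}).
\]
So $y_t=V_{v_t}$ along this branch, and $F(\omega)=V(\omega)$.

Next we reveal $\omega'$. The probability that exactly one bit of $v_0$ is
flipped, and that this bit was $1$, is at least
$\frac14(1-1/L)^{L-1}\ge1/(4e)$. The probability that some leaf has more than
$\lambda$ flipped bits is at most $L/\lambda!=o(1)$. Thus with probability at
least $1/12$, $z_{v_0}$ decreases by exactly $1$ and no $z_v$ changes by more
than $\lambda$. In that case $|V_v(\omega')-b_v|\le\lambda+4\le2\lambda$ for
all $v$, whatever the $\xi_v$ are. Hence (\ref{e.local}) applies to the values
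of the children at $\omega'$ as well as at $\omega$.

Lastly we reveal the $\xi_v$ from the leaves upwards. If
$V_{v_{t-1}}(\omega)-V_{v_{t-1}}(\omega')=1$, then the two values of $G_{v_t}$
differ by exactly $1$, by (\ref{e.local}). They do not depend on $\xi_{v_t}$,
so $V_{v_t}(\omega)-V_{v_t}(\omega')=1$ with conditional probability
$1/\Lambda$. Multiplying all these probabilities and choosing the best of the
seven values of $\theta$, we see that the left side of (\ref{e.claim}) is at
least $(2\Lambda)^{-\ell}/168$. Since $\Lambda=O(\lambda)$, this proves
(\ref{e.claim}).

As $F(\omega')\le V(\omega')$, we can now fix the $N_v$ and $\xi_v$ in such a
way that the indicator $g$ of $\{F\ge\theta\}$ has
$\NS_{1/L}(g)\ge\lambda^{-2\ell}$.

\medskip\noindent
{\bf The circuit.}
Rounding an argument of a nondecreasing function down to a prescribed residue
class cannot increase its value, and for the correct class it changes nothing.
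We use this twice. First, for $H=H_{v,\calP}$ it gives
\begin{equation}\label{e.H}
H(\sigma)=\max_{r\in\{0,\dots,Q-1\}^k}\Bigl(H(r)+p\Lambda\sum_{j=1}^k
\Bigl\lfloor\frac{\sigma_j-r_j}{Q}\Bigr\rfloor\Bigr).
\end{equation}

Second, fix a branch and note that $\psi_t(y+Q)=\psi_t(y)+p$. Choose
$r_0,\dots,r_{\ell-1}\in\{0,\dots,Q-1\}$, put $r_\ell=\theta$, and define
\[
q_0=\Bigl\lfloor\frac{y_0-r_0}Q\Bigr\rfloor,\qquad
q_t=\Bigl\lfloor\frac{\psi_t(r_{t-1}+Qq_{t-1})-r_t}{Q}\Bigr\rfloor .
\]
Then $r_t+Qq_t\le y_t$ for all $t$. Equality holds for all $t<\ell$ if each of
these $r_t$ is the residue of $y_t$. Hence $y_\ell\ge\theta$ if and only if
$q_\ell\ge0$ for some choice of $r_0,\dots,r_{\ell-1}$. Put
$\beta_t=\lfloor(\psi_t(r_{t-1})-r_t)/p\rfloor$. Since $Q=pW$, periodicity
gives $q_t=\lfloor(q_{t-1}+\beta_t)/W\rfloor$, and by induction
\[
q_\ell=\Bigl\lfloor W^{-\ell}\Bigl(q_0+\sum_{t=1}^\ell
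W^{t-1}\beta_t\Bigr)\Bigr\rfloor .
\]
Therefore $g=1$ if and only if, for some branch and some
$r_0,\dots,r_{\ell-1}$,
\begin{equation}\label{e.final}
q_0+\sum_{t=1}^\ell W^{t-1}\beta_t\ge0 .
\end{equation}
Each $\beta_t$ involves $\psi_t$ only at the constant $r_{t-1}$, so the
$\beta_t$ can be computed in parallel.

Say that an integer-valued function $\varphi$ of the bits is {\em available at
depth $j$} if all the nonconstant indicators of the events $\{\varphi\ge t\}$,
$t\in\Z$, are computed by gates of depth at most $j$. A nondecreasing
integer-valued function of $\varphi$ is then available at the same depth. Up to
an additive constant, $\varphi$ is the sum of these indicators. So a
combination of such functions with nonnegative integer coefficients is
available at depth $j+1$, with the coefficients realized by repeated wires. A
maximum of such functions is also available at depth $j+1$, using OR gates.

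Now $q_0$ and the $b_v$ are available at depth $1$. The sums of $b^v[i,r]$ over
intervals, for $0\le r<Q$, are available at depth $2$. The expressions
maximized in (\ref{e.H}) are available at depth $3$. Hence $\Gamma_v(b^v[i,r])$
and the $\beta_t$ are available at depth $4$. The tests (\ref{e.final}) have
depth $5$ and their OR has depth $6$.

There are $LQ^\ell=L^{O(1)}$ tests (\ref{e.final}), at most $K^T$ partitions
$\calP$, and at most $Q^T$ terms in (\ref{e.H}). All coefficients, and the
lengths of the ranges of all the functions used, are $L^{O(1)}$. The size is
therefore $L^{O(1)}(KQ)^{T}\le L^{O(1)}2^{O(hT)}$, as required.
\end{pf}

\section{Proofs of the main results}

It remains to amplify. As in \cite{O,MO}, we do this by composing with iterated
$3$-majority and with the tribes function of Ben-Or and Linial \cite{BL}. We
first collect the standard facts that we need. A function is {\em balanced} if
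it equals $1$ with probability $1/2$, and $f\circ g$ denotes $f$ applied to
copies of $g$ on disjoint blocks of consecutive bits.

\medskip\noindent
{\bf (a) Balancing.} Given $g$, let $g^\dagger(y)=1-g(1-y_1,\dots,1-y_n)$. A
monotone threshold circuit for $g$ becomes one for $g^\dagger$ by changing the
thresholds. Let $\tilde g$ be the majority of $g(x)$, $g^\dagger(y)$ and one
further bit $\zeta$, all on disjoint variables. Conditioning on $\zeta$ shows
that $\tilde g$ is balanced. It changes under noise if $g(x)$ changes while
$g^\dagger(y)$ and $\zeta$ are unchanged and unequal. Hence
$\NS_\ep(\tilde g)\ge\NS_\ep(g)/8$.

\medskip\noindent
{\bf (b) Composition.} If $g$ is balanced, then $(g(\omega),g(\omega^\ep))$ is
a fair bit together with its noisy version at rate $\NS_\ep(g)$. So
$\NS_\ep(g)\ge\gamma$ implies $\NS_\ep(f\circ g)\ge\NS_\gamma(f)$.

\medskip\noindent
{\bf (c) Iterated 3-majority.} The majority of three bits has
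$\NS_\gamma=\frac32\gamma-\frac32\gamma^2+\gamma^3$, which is at least
$9\gamma/8$ for $\gamma\le1/4$. By (b), an iterated $3$-majority on
$\gamma^{-O(1)}$ bits has $\NS_\gamma\ge1/4$. Note that a balanced $g$ with
$\NS_\ep(g)\ge1/4$ satisfies
\begin{equation}\label{e.ready}
0.49\le\Pro(g(\omega)=1)\le0.5,\qquad
\Pro(g(\omega)=g(\omega^\ep)=1)\le3/8 .
\end{equation}

\medskip\noindent
{\bf (d) Tribes.} Suppose that $g$ satisfies (\ref{e.ready}), and call the two
probabilities there $\pi$ and $\pi'$, so that $\pi'\le0.8\pi$. Let $f$ be the
OR of $t=\lceil\pi^{-w}\rceil$ ANDs, each of $w$ copies of $g$, all on disjoint
variables. For large $w$, at most $3^w$ copies are used. We have
$\Pro(f=0)=(1-\pi^w)^t\to1/e$ as $w\to\infty$, and
\[
\Cov_\ep(f)=(1-2\pi^w+(\pi')^w)^t-(1-\pi^w)^{2t}\le t(\pi')^w\le2\cdot0.8^w .
\]

\begin{pf}{Proof of Theorem \ref{t.main}}
Let $m$ be large. Put $\eta=1/(2C_0)$, $h=\lfloor(\log m)^\eta\rfloor$ and
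$K=2^h$, so that $2^{(2h)^{C_0}}\le m$. Define
\[
\ell_1=\Bigl\lceil\frac{\log m}h\Bigr\rceil,\qquad\lambda_1=h\ell_1,\qquad
\ell_{k+1}=\Bigl\lceil\frac{3\ell_k\log\lambda_1}{h}\Bigr\rceil,\qquad
L_k=K^{\ell_k}.
\]
Then $\ell_{k+1}\le\max(1,(\log m)^{-\eta/2}\ell_k)$. Hence $\ell_r=1$ for some
$r$ bounded by an absolute constant, and $\ell_2+\dots+\ell_r=o(\ell_1)$. Thus
$L_1\ge m$ and $L_1\cdots L_r=m^{1+o(1)}$.

We have $L_k\ge K\ge L_0$ and $\log L_k\le\lambda_1\le K$, so Proposition
\ref{p.tree} applies for each $k\le r$. Together with (a), it gives a balanced
function $g_k$ of $2L_k^2+1$ bits, with a monotone threshold circuit of depth
$7$ and size $m^{O(1)}$, such that
\[
\NS_{1/L_k}(g_k)\ge\lambda_1^{-3\ell_k}\ge1/L_{k+1}.
\]
By (b), $\NS_{1/m}(g_r\circ\dots\circ g_1)\ge\lambda_1^{-3}$.

By (c), applying an iterated $3$-majority on $(\log m)^{O(1)}$ bits on top of
this gives a function $g$ that satisfies (\ref{e.ready}) with $\ep=1/m$. The
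tree of this iterated majority can be cut into a bounded number of layers of
subtrees, each subtree having at most $\log m$ leaves. Each subtree is a
monotone OR of at most $m$ ANDs. So $g$ has a monotone threshold circuit of
bounded depth and size $m^{O(1)}$.

Now apply (d) with $w=\lceil\log\log m\rceil$. The resulting functions have
$m^{2+o(1)}$ variables, bounded depth and size $m^{O(1)}$, and they are
sensitive at rate $1/m$. Given $n$, take the largest $m$ for which at most $n$
variables are used, and ignore the remaining bits. Then $m=n^{1/2-o(1)}$.
\end{pf}

\begin{pf}{Proof of Theorem \ref{t.three}}
Let $m=2^h$ be large, and take $\ell=1$ and $L=K=m$ in the proof of Proposition
\ref{p.tree}. Let $g_0$ be the indicator of $\{V\ge\theta\}$. By
(\ref{e.claim}), $\NS_{1/m}(g_0)$ has mean at least $h^{-2}$ over the choice of
$N_o$ and $\xi_o$. So it is at least $h^{-2}/2$ with probability at least
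$h^{-2}/2$. Since $V$ is a function of $N_o(z/s)$, we have
$\cert(g_0,\omega)\le\cert(N_o,z/s)$. By Proposition \ref{p.est}(iv) and
Markov's inequality, we can fix $N_o$ and $\xi_o$ so that
\[
\NS_{1/m}(g_0)\ge h^{-2}/2\qquad\mbox{and}\qquad
\E[\cert(g_0,\omega)]\le4h^2(2h)^c .
\]
By (a), (b) and (c), there is a balanced monotone function $g_1$ with
$\NS_{1/m}(g_1)\ge1/4$ which is a function of $h^{O(1)}$ copies of $g_0$,
copies of $g_0^\dagger$ and single bits, on disjoint intervals. The size of the
smallest certificate has the same law for $g_0^\dagger$ as for $g_0$, and
certificates for the pieces combine into one for $g_1$. Hence there is a
$T'=h^{O(1)}$ with $\Pro(\cert(g_1,\omega)>T')\le0.01$.

For every $x$ with $g_1(x)=1$ and every certificate $\calP$ at $x$ with at most
$T'$ parts, form the term
\[
\bigwedge_{I\in\calP}\Bigl\{\sum_{i\in I}y_i\ge\sum_{i\in I}x_i\Bigr\}.
\]
Let $g(y)$ be the OR of the distinct terms, of which there are $m^{O(T')}$. If
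$y$ satisfies such a term, then changing some ones of $y$ to zeros gives a
point with the same sums as $x$. This point has $g_1=1$, and so $g_1(y)=1$.
Thus $g\le g_1$, and $\Pro(g\ne g_1)\le0.01$. It follows that $g$ satisfies
(\ref{e.ready}) with $\ep=1/m$.

Apply (d) with $w=\lceil\log h\rceil$, and expand each AND of $w$ copies of $g$
by the distributive law. This gives an OR of ANDs of monotone threshold gates,
of size $m^{O(wT')}=2^{h^{O(1)}}$, on $m^2h^{O(1)}$ variables. These functions
are sensitive at rate $1/m$. Given $n$, take the largest $m=2^h$ for which at
most $n$ variables are used. Then $m\ge\sqrt n/(\log n)^{O(1)}$.
\end{pf}

\begin{pf}{Proof of Corollary \ref{c.J}}
In either of the last two proofs, take $w=\lceil\log m\rceil$ instead. The
number of variables is now between $m^2$ and $m^4$ for large $m$, and the
bounds on depth and size keep their form. By (d), $\Pro(f=0)\to1/e$ and
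$\Cov_{1/m}(f)\le2m^{-0.3}$. For $|S|\le m/4$ we have $(1-2/m)^{|S|}\ge1/2$.
Since the variance of $f$ is at most $1/4$, (\ref{e.fourier}) gives
\[
J(f)\le2\Cov_{1/m}(f)+1/m=O(m^{-0.3}).
\]
Choosing $m$ to be a power of two with $n^{1/4}/2\le m\le n^{1/4}$ completes
the proof.
\end{pf}

\begin{thebibliography}{99}

\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm, Noise sensitivity of
Boolean functions and applications to percolation, {\em Publ. Math. IH\'ES}
{\bf 90} (1999), 5--43.

\bibitem{BL} M. Ben-Or and N. Linial, Collective coin flipping, in
{\em Randomness and Computation} (S. Micali, ed.), 1989, 91--115.

\bibitem{Bo} R. B. Boppana, The average sensitivity of bounded-depth circuits,
{\em Inform. Process. Lett.} {\bf 63} (1997), 257--261.

\bibitem{GS} P. Gopalan and R. A. Servedio, Learning and lower bounds for
$\mathrm{AC}^0$ with threshold gates, in {\em Proc. APPROX--RANDOM}, 2010.

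\bibitem{HG} J. H{\aa}stad and M. Goldmann, On the power of small-depth
threshold circuits, {\em Comput. Complexity} {\bf 1} (1991), 113--129.

\bibitem{Ka} G. Kalai, Three puzzles on mathematics, computation, and games, in
{\em Proc. International Congress of Mathematicians}, 2018; arXiv:1801.02602.

\bibitem{Kane} D. M. Kane, The average sensitivity of an intersection of half
spaces, in {\em Proc. 46th STOC}, 2014, 437--440.

\bibitem{LMN} N. Linial, Y. Mansour and N. Nisan, Constant depth circuits,
Fourier transform, and learnability, {\em J. ACM} {\bf 40} (1993), 607--620.

\bibitem{MO} E. Mossel and R. O'Donnell, On the noise sensitivity of monotone
functions, {\em Random Structures Algorithms} {\bf 23} (2003), 333--350.

\bibitem{O} R. O'Donnell, Hardness amplification within NP, {\em J. Comput.
System Sci.} {\bf 69} (2004), 68--94.

\bibitem{P} Y. Peres, Noise stability of weighted majority,
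arXiv:math/0412377.

\bibitem{T} M. Talagrand, How much are increasing sets positively correlated?,
{\em Combinatorica} {\bf 16} (1996), 243--258.

\bibitem{Y} A. C.-C. Yao, Circuits and local computation, in {\em Proc. 21st
STOC}, 1989, 186--196.

\end{thebibliography}

\end{document}
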